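\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\caG}{\mathcal G}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caS}{\mathcal S}
\newcommand{\mfb}{\mathfrak b}
\newcommand{\dd}{\mathrm d}
\newcommand{\iu}{\mathrm i}
\newcommand{\ep}[1]{\mathrm e^{#1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cha}{\mathrm{cha}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defin}{Definition}

\begin{document}

\title[Disordered wires without isotropy]{Disordered quantum wires without isotropy: Ohm's law, universal conductance fluctuations and the DMPK limit}
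\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the conductance of the weakly disordered Anderson model on a strip with $N$ open channels. Bachmann, Butz and De Roeck derived the DMPK equation from this model in the symmetry class $\beta=2$, at the price of sending the transverse hopping to zero. We keep the hopping fixed, so that the channels have different velocities, and prove that the DMPK theory nevertheless emerges as $N\to\infty$, for both $\beta=1$ and $\beta=2$. In the whole diffusive regime we obtain Ohm's law with an explicit mean free path, the weak localization correction, and Gaussian conductance fluctuations of variance $2/(15\beta)$. This establishes the two conjectures stated by these authors, for all but countably many energies in their range. On the scale of the localization length the transmission eigenvalues have DMPK statistics, and beyond it we find the sharp decay rate of the conductance. For almost every energy, the results on the first two regimes persist when the disorder is only polynomially small in $N$.
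\end{abstract}

\maketitle

\section{Introduction}

Section~\ref{sub:phen} recalls what physics predicts for a disordered wire, and Section~\ref{sub:goals} describes our results and their place in the literature. Section~\ref{sec:rmt} introduces a class of anisotropic transfer matrix ensembles and states a universality theorem for them. Section~\ref{sec:micro} applies it to the Anderson model. The proofs occupy Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

\subsection{Phenomenology}\label{sub:phen}

Consider a wire with $N\gg1$ channels, length $L$ and mean free path $\ell$. For disorder of strength $\lambda$ one has $\ell\sim\lambda^{-2}$. The dimensionless conductance $g$ is expected to depend on the material only through $\ell$ and the Dyson index, which is $\beta=1$ with time reversal symmetry and $\beta=2$ without; see \cite{Bee}. In the diffusive regime $\ell\ll L\ll N\ell$, the mean of $g$ should be $N\ell/L$ and its variance a universal constant \cite{LS}. For $L\gg N\ell$ the wire is an insulator, with $\log g\approx-2L/(\beta N\ell)$. Bachmann, Butz and De Roeck \cite{BBD} formulated the diffusive predictions as follows. In both statements, first $\lambda\to0$, then $N\to\infty$, and finally $L/\ell\to\infty$.

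\medskip
\noindent\textbf{Conjecture 1} (Ohm's law). $\ N^{-1}\bbE g=\ell/L+o(\ell/L)$.

\smallskip
\noindent\textbf{Conjecture 2} (Universal conductance fluctuations). $\ \Var g=2/(15\beta)+o(1)$.

\subsection{Setup, goals, and results}\label{sub:goals}

The theory of Dorokhov \cite{Dor} and of Mello, Pereyra and Kumar \cite{MPK} (DMPK) postulates that all bases of channels are statistically equivalent. This isotropy yields a closed equation for the transmission eigenvalues. For that equation, Ohm's law was proved in \cite[Theorem 2]{BBD}, following Mello and Stone \cite{MS}. For $\beta=2$ its solution is determinantal. After work of Wang and Yao \cite{WY} on an approximating ensemble, Wang and Wolfs \cite{WW} used this structure to prove $\Var g\to1/15$ throughout the diffusive regime and to compute the local statistics. The DMPK diffusion also governs critical Gaussian block band matrices, as shown by Ghosal and Remy \cite{GR}, and Grabsch \cite{Gra} has computed the Lyapunov spectrum of an isotropic continuum wire. All these results rest on an exact invariance in channel space.

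The Anderson model has no such invariance. Its transfer matrix has a diffusion limit as $\lambda\to0$ \cite{BdR,VV,BBD,SV}, but the limit remembers the velocities of the channels; see also \cite{RS}. The main theorem of \cite{BBD} therefore sends the transverse hopping to zero, which makes the velocities equal. The transmission eigenvalues then follow the DMPK equation if $\beta=2$, but not if $\beta=1$. Two questions were left open there: whether the deviation for $\beta=1$ disappears as $N\to\infty$, and whether the conjectures hold at fixed hopping. Physicists have studied inequivalent channels \cite{MT,GG}, and the supersymmetric sigma model supports a positive answer \cite{BF}. We know of no proof.

We answer both questions affirmatively in Theorems~\ref{thm:rmt} and~\ref{thm:micro}. If $v_\nu$ are the velocities, the mean free path is
\[
\ell=\lambda^{-2}\,\frac{\sum_\nu v_\nu}{\sum_\nu v_\nu^{-1}}\,.
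\]
Our estimates are uniform in $L/\ell$ and $N$. They thus cover the entire diffusive regime, and not only the iterated limit of the conjectures. They also give the weak localization correction, a central limit theorem, the universality of the crossover $L\sim N\ell$, and the localization length $\beta N\ell$. Finally, in the diffusive and crossover regimes the limit $\lambda\to0$ can be replaced by a condition $\lambda\le N^{-K}$.

The proof uses no exact solution. Let $t$ be the transmission matrix and $W=\diag(1/v_\nu)$. The transmission eigenvalues feel the velocities essentially only through $t^*Wt$ and its mirror image. We show that $t^*Wt$ is close to a deterministic multiple of $t^*t$. The reason is that the matrices $t^*At$, with $A$ diagonal, evolve up to a small noise by a rapidly mixing Markov chain on the channels. The rates of this chain depend on the reflection probabilities, which solve a noisy version of the Ambartsumian--Chandrasekhar equation of radiative transfer \cite{Cha}. To treat long wires, we attach an ideal DMPK wire to one end of the sample and gradually trade the length of one for the length of the other.

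\section{Random matrix theory: wires with unequal channels}\label{sec:rmt}

\subsection{Transfer matrices and symmetries}

Let $\beta\in\{1,2\}$, $\epsilon=2/\beta-1$ and $N\ge2$. The coordinates of $\mathbb C^{2N}$ are labelled by $a=(\sigma,\nu)\in\{+,-\}\times\{1,\dots,N\}$. We set $\bar a=(-\sigma,\nu)$ and $\Sigma=\diag(\sigma_a)$. A \emph{transfer matrix} is a matrix $G$ with $G^*\Sigma G=\Sigma$. For $\beta=1$ we also require $G_{\bar a\bar b}=\overline{G_{ab}}$. The associated scattering matrix
\begin{equation}\label{eq:S}
S=\begin{pmatrix}t&r\\ r'&t'\end{pmatrix}
=\begin{pmatrix}(G_{++}^*)^{-1}&G_{+-}G_{--}^{-1}\\ -G_{--}^{-1}G_{-+}&G_{--}^{-1}\end{pmatrix}
\end{equation}
is unitary. For $\beta=1$ it satisfies $t'=t^T$, $r=r^T$ and $r'=r'^T$. The transmission eigenvalues $T(G)=(T_1\ge\dots\ge T_N)\in(0,1]^N$ are the eigenvalues of $t^*t$. We write
\[
p_k=\sum_iT_i^k,\qquad g=p_1 .
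\]
Since $G^{-1}=\Sigma G^*\Sigma$, we have $T(G^{-1})=T(G)$.

\subsection{Anisotropic ensembles}

Fix $\Lambda\ge2$. Take weights $w_a=w_{\bar a}=w_\nu\in[\Lambda^{-1},\Lambda]$, which play the role of inverse velocities. Take also numbers $\vartheta_{ab}=\vartheta_{ba}=\vartheta_{\bar a\bar b}\ge-\frac12$ with $\sum_b|\vartheta_{ab}|\le\Lambda$ for all $a$.

\begin{defin}\label{def:ens}
Let $H$ be the Hermitian matrix Brownian motion with covariance
\begin{equation}\label{eq:cov}
\dd H_{ab}\,\dd H_{cd}=\frac{w_aw_b}{N}(1+\vartheta_{ab})\big(\delta_{ad}\delta_{bc}+\epsilon\,\delta_{a\bar c}\delta_{b\bar d}\big)\,\dd s .
\end{equation}
The ensemble with parameters $(w,\vartheta)$ is the solution of the Stratonovich equation
\begin{equation}\label{eq:sde}
\dd\caG=\iu\Sigma\,\dd H\circ\caG,\qquad \caG(0)=1 .
\end{equation}
Its resistivity is $\kappa=\sum_\nu w_\nu\big/\sum_\nu w_\nu^{-1}$.
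\end{defin}

The ideal ensemble $\caM(s)$ of \cite[Section 2.2]{BBD}, whose transmission eigenvalues solve the DMPK equation \cite{Butz}, belongs to this class. It has $w_\nu^2=N/(N+\epsilon)$, with $\vartheta_{ab}=\epsilon/N$ if $\sigma_a=\sigma_b$ and $\vartheta_{ab}=0$ otherwise.

\subsection{Universality of thick wires}

Constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $\Lambda$ unless stated otherwise. Let
\[
m_k=\int_0^1T^k\,\frac{\dd T}{2T\sqrt{1-T}},\qquad\text{so that}\quad m_1=1,\quad m_2=\tfrac23,\quad m_3=\tfrac8{15}.
\]

\begin{thm}[Universality]\label{thm:rmt}
The following holds for every ensemble $\caG(s)$ of Definition~\ref{def:ens}.

\smallskip\noindent
\textup{(i) Diffusive regime.} There is $s_0=O(1)$, independent of $s$, such that for $1\le s\le N$ and $\theta=s^{-1/2}+s/N$,
\[
\bbE g=\frac{N}{\kappa(s+s_0)+O(\ep{-cs})}-\frac\epsilon3+O(\theta),\qquad
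\Var g=\frac2{15\beta}+O(\theta).
\]
The law of $g-\bbE g$ is within Wasserstein-$1$ distance $C\theta^{1/2}$ of the centered Gaussian of variance $2/(15\beta)$. Moreover $\bbE|\frac{\kappa s}{N}p_k-m_k|\le C_k\theta$ for every integer $k\ge1$.

\smallskip\noindent
\textup{(ii) Crossover.} Let $\delta>0$. Let $f$ be a $C^2$ function of $(p_1,\dots,p_k)\in\bbR^k$ whose first and second derivatives grow at most polynomially. For all $s\ge\delta N$ and every deterministic transfer matrix $G_0$,
\[
\big|\bbE f\big(\caG(s)G_0\big)-\bbE f\big(\caM(\kappa s)G_0^{-1}\big)\big|\le C_{f,\delta}\,N^{-1/2}.
\]

\smallskip\noindent
\textup{(iii) Localized regime.} For $s\ge N$ we have $\bbE g\le C\ep{-cs/N}$ and
\[
\bbE\Big|\frac{N}{\kappa s}\log g+\frac2\beta\Big|\le C\Big(\sqrt{\frac Ns}+\frac1{\sqrt N}\Big).
\]
\end{thm}

For $G_0=1$, part (ii) compares the laws of the transmission eigenvalues of $\caG(s)$ and $\caM(\kappa s)$. For general $G_0$ it compares transition probabilities, because $T(\caM(\cdot)G_0^{-1})$ is the DMPK process started at $T(G_0)$.

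\section{A microscopic model}\label{sec:micro}

\subsection{The Hamiltonian; channels and resonances}

We use the model of \cite{BBD}. The Hamiltonian on $l^2(\bbZ\times\bbZ_N)$ is $H_{\rm kin}+\lambda V$, where
\begin{align*}
(H_{\rm kin}\Psi)(x,z)={}&\Psi(x+1,z)+\Psi(x-1,z)\\
&+\sum_{\pm}\ep{\pm\iu\varphi/N}\big[h_1\Psi(x,z\pm1)+h_2\Psi(x\mp1,z\pm1)\big].
\end{align*}
The potential vanishes unless $1\le x\le L$. There its values are real and i.i.d., with mean $0$ and variance $1$. The magnetic flux is $\varphi=0$ (then $\beta=1$) or $\varphi\in(0,\pi)$ (then $\beta=2$). The flux, the hoppings $h_1,h_2>0$ and the energy $E$ are \emph{independent of $\lambda$ and $N$}. As in \cite{BBD} we assume
\begin{equation}\label{eq:energy}
|E|+2h_1+2h_2<2,
\end{equation}
so that all channels are open.

For $\phi\in\bbR/2\pi\bbZ$ write $1+h_2\ep{\iu\phi}=\varrho(\phi)\ep{\iu\alpha(\phi)}$ with $\varrho>0$ and $|\alpha|<\pi/2$, and put
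\[
q(\phi)=\arccos\frac{E-2h_1\cos\phi}{2\varrho(\phi)},\qquad
v(\phi)=\sqrt{4\varrho(\phi)^2-(E-2h_1\cos\phi)^2}.
\]
To $a=(\sigma,\nu)$ we assign $\phi_a=(\varphi+2\pi\nu)/N$ if $\beta=2$, and $\phi_a=2\pi\sigma\nu/N$ if $\beta=1$. Set
\[
k_a=\alpha(\phi_a)-\sigma_aq(\phi_a),\qquad w_a=1/v(\phi_a),\qquad
\Psi_a(x,z)=\sqrt{w_a/N}\;\ep{\iu k_ax+\iu(\phi_a-\varphi/N)z}.
\]
Then $H_{\rm kin}\Psi_a=E\Psi_a$, and this wave has velocity $\sigma_av(\phi_a)$ and unit flux. By \eqref{eq:energy}, $w_a=w_{\bar a}\in[\Lambda^{-1},\Lambda]$ with $\Lambda$ independent of $N$.

Identify $a$ with $(\sigma_a,\phi_a)$ and write $-a=(-\sigma_a,-\phi_a)$. For $\beta=1$ this is $\bar a$, and for $\beta=2$ it is not a channel. By a \emph{quadruple} we mean $(a,b,c,d)$ with $\phi_a-\phi_b+\phi_c-\phi_d=0$, and we put $\Omega=k_a-k_b+k_c-k_d$. A quadruple is \emph{trivial} if
\[
(a,c)=(b,d),\qquad\text{or}\quad(a,c)=(d,b),\qquad\text{or}\quad(c,d)=(-a,-b).
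\]
In that case $\Omega=0$. Adapting \cite{VV,BBD}, let $\cha_N$ be the minimum of $|\ep{\iu\Omega}-1|$ over the nontrivial quadruples of channels. We need to exclude resonances for all $N$ at once.

\begin{lma}\label{lma:res}
Fix $h_1,h_2,\varphi$ and consider energies satisfying \eqref{eq:energy}. For all but countably many $E$ we have $\cha_N>0$ for every $N$. For almost every $E$ there is $K_0$ such that $\cha_N\ge N^{-K_0}$ for all large $N$.
\end{lma}

\subsection{The transfer matrix}

Expand a solution of the Schr\"odinger equation in the waves $\Psi_a$ on either side of the layer $x$. The two coefficient vectors are related by the transfer matrix $1+\iu\lambda\Sigma H_x$, where
\[
(H_x)_{ab}=-\sum_z\overline{\Psi_a(x,z)}\,V(x,z)\,\Psi_b(x,z).
\]
The transfer matrix of the sample is thus $A^\lambda(L)=(1+\iu\lambda\Sigma H_L)\cdots(1+\iu\lambda\Sigma H_1)$. Up to the labelling of channels, it is the matrix of the same name in \cite[Sections 3.3 and 4]{BBD}. For a quadruple,
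\begin{equation}\label{eq:microcov}
\bbE\,(H_x)_{ab}(H_x)_{cd}=N^{-1}\sqrt{w_aw_bw_cw_d}\;\ep{-\iu x\Omega},
\end{equation}
and for all other $(a,b,c,d)$ this expectation vanishes.

\subsection{The weak coupling limit}

We can now state the main theorem.

\begin{thm}\label{thm:micro}
Fix $h_1,h_2>0$ and $\varphi\in[0,\pi)$, and consider energies satisfying \eqref{eq:energy}. Let $\caG$ be the ensemble with $w_a=1/v(\phi_a)$, $\vartheta_{a\bar a}=-\epsilon/2$ and all other $\vartheta_{ab}=0$.

\smallskip\noindent
\textup{(a)} For all but countably many $E$ and for every $N$, the process $T(A^\lambda(\lfloor\lambda^{-2}s\rfloor))$ converges in law to $T(\caG(s))$ as $\lambda\to0$. The limit obeys all of Theorem~\ref{thm:rmt}, with constants independent of $N$.

\smallskip\noindent
\textup{(b)} Suppose that $\bbE|V(x,z)|^3<\infty$. For almost every $E$ and every $D>0$ there are $K,N_0$ such that, if $N\ge N_0$, $0<\lambda\le N^{-K}$ and $s=\lambda^2L\le N^D$, then
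\[
\big|\bbE F\big(T(A^\lambda(L))\big)-\bbE F\big(T(\caG(s))\big)\big|\le N^{-D}
\]
for every $F:[0,1]^N\to[-1,1]$ that is $1$-Lipschitz in the maximum norm. Consequently, for $K$ large enough (depending also on $f$), Theorem~\ref{thm:rmt}\textup{(i)}, and \textup{(ii)} with $G_0=1$ and $s\le N^D$, hold with $A^\lambda(L)$ in place of $\caG(s)$.
\end{thm}

\subsection{Discussion}

Put $\ell=1/(\kappa\lambda^2)$, so that $L/\ell=\kappa s$. As $N\to\infty$, $\kappa$ tends to $\int v^{-1}\dd\phi\big/\int v\,\dd\phi$. Since $g\le N$, part (a) gives, at fixed large $L/\ell$,
\[
\limsup_{N\to\infty}\,\lim_{\lambda\to0}\Big|\frac{\bbE g}{N}-\frac\ell L\Big|\le C\Big(\frac\ell L\Big)^2,\qquad
\limsup_{N\to\infty}\,\lim_{\lambda\to0}\Big|\Var g-\frac2{15\beta}\Big|\le C\Big(\frac\ell L\Big)^{1/2}.
\]
These are Conjectures 1 and 2, for both the upper and the lower limit in $N$. The ensemble $\mathcal A(s)$ of \cite[Theorem 8]{BBD} has the transmission eigenvalues of the special case $w_\nu=(4-E^2)^{-1/2}$; see the proof of (a). Its deviation from the ideal $\beta=1$ ensemble thus disappears in thick wires.

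Two restrictions remain. First, we keep the hypothesis \eqref{eq:energy} of \cite{BBD}. Without it there may be evanescent channels and arbitrarily slow open ones, whereas our constants depend on $\Lambda$. Second, one expects $N\lambda^2\ll1$ to suffice in (b). We do not prove this, and our exponent $K$ is not explicit.

\section{Proof of the thick-wire limits}\label{sec:proof1}

We prove Theorem~\ref{thm:rmt}. We write $\|\cdot\|$ and $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt norms, $|\cdot|_1$, $|\cdot|_2$, $|\cdot|_\infty$ for norms on $\bbR^N$, and $\|\cdot\|_n$ for the norm of $L^n(\mathbb P)$. The exponent $n\ge2$ is arbitrary, and constants may depend on it and on the indices of the $p_k$ involved. A \emph{test vector} is a deterministic $A\in\bbR^N$ with $|A|_\infty\le1$. We also regard it as a diagonal matrix. We put $\one=(1,\dots,1)$, $W=\diag(w_\nu)$ and $\omega=N^{-1}\sum_\nu w_\nu$.

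For an It\^o process $\dd x=b\,\dd s+\dd M$, we call $b$ its drift and $\dd\langle M\rangle/\dd s$, summed over all real components, its \emph{variance rate}. The Burkholder--Davis--Gundy and Minkowski inequalities give, for any Euclidean norm and with $C$ independent of the dimension,
\begin{equation}\label{eq:bdg}
\big\||x(s)-x(0)|\big\|_n\le\int_0^s\big\||b|\big\|_n\dd u+C\Big(\int_0^s\|\text{variance rate}\|_{n/2}\,\dd u\Big)^{1/2}.
\end{equation}
In Sections~\ref{sub:eig}--\ref{sub:equiv}, equation \eqref{eq:sde} is started from an \emph{arbitrary} deterministic transfer matrix, with conductance $g_0$.

\subsection{The scattering matrix and its eigenvalues}\label{sub:eig}

By \eqref{eq:cov}, $\dd H\,K\,\dd H=\caS(K)\dd s$ with
\[
\caS(K)_{ad}=\delta_{ad}\frac{w_a}N\sum_bw_b(1+\vartheta_{ab})K_{bb}+\epsilon\frac{w_aw_d}N(1+\vartheta_{a\bar d})K_{\bar d\bar a}.
\]
Let $\mathbf W=W\oplus W$. Bounding the terms containing $\vartheta$ by Schur's test, we get in operator norm
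\begin{equation}\label{eq:self}
\caS(K)=N^{-1}\Tr(\mathbf WK)\,\mathbf W+O(\|K\|/N).
\end{equation}
Also, $\Tr(K\dd H)$ has variance rate at most $C\|K\|_\HS^2/N$. Summing over entries, $K_1\dd HK_2$ has variance rate at most $C\|K_1\|_\HS^2\|K_2\|_\HS^2/N$.

Differentiate the identity $\caG\left(\begin{smallmatrix}1&0\\ r'&t'\end{smallmatrix}\right)=\left(\begin{smallmatrix}t&r\\0&1\end{smallmatrix}\right)$ and pass to the It\^o form. The result is
\begin{equation}\label{eq:dS}
\dd S=\begin{pmatrix}1&r\\0&t'\end{pmatrix}\Big(\iu\,\dd H-\tfrac12\caS(J)\,\dd s\Big)\begin{pmatrix}t&r\\0&1\end{pmatrix},\qquad J=\begin{pmatrix}1&2r\\0&1\end{pmatrix}.
\end{equation}
Here $\frac12\caS(J)=\omega\mathbf W+O(1/N)$ and $\caS(J)_{-+}=0$. The equation is invariant under
\[
(t,r,r',t')\mapsto(t'^T,r^T,r'^T,t^T),\qquad H_{ab}\mapsto H_{\bar b\bar a},
\]
and this map preserves the law of $H$. We call it the \emph{mirror symmetry}. Define
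\begin{gather*}
X=t^*t=1-r'^*r',\qquad Y=t^*Wt,\qquad\tau_\mu=(tt^*)_{\mu\mu},\\
X'=t't'^*=1-r'r'^*,\qquad Y'=t'Wt'^*,\qquad\tau'_\mu=(t'^*t')_{\mu\mu}.
\end{gather*}
The failure of isotropy is measured by
\begin{align*}
\eta&=\|Y-\sqrt\kappa X\|_\HS+\|Y'-\sqrt\kappa X'\|_\HS+|\tau|_2+|\tau'|_2,\\
\zeta&=|\Tr Y-\sqrt\kappa g|+|\Tr Y'-\sqrt\kappa g| .
\end{align*}
Note that $\eta\le C\sqrt{p_2}$ and $p_2\le\min(g,g^2)$. On functions of the power sums, let $\caL=\sum_k(\caL p_k)\partial_k+\frac12\sum_{k,l}\Gamma_{kl}\partial_k\partial_l$, where, with $i,j\ge1$,
\begin{align*}
\caL p_k&=k\Big(\sum_{i+j=k}p_ip_j-\sum_{i+j=k+1}p_ip_j\Big)+\epsilon\big(k(k-1)p_k-k^2p_{k+1}\big),\\
\Gamma_{kl}&=\frac{4kl}\beta(p_{k+l}-p_{k+l+1}).
\end{align*}

\begin{lma}\label{lma:gen}
We have
\begin{align*}
\text{drift of }p_k&=\frac\kappa N\caL p_k+O\Big(\frac{(1+g)(\zeta+\sqrt{p_2}\,\eta)}N\Big),\\
\frac{\dd\langle p_k,p_l\rangle}{\dd s}&=\frac\kappa N\Gamma_{kl}+O\Big(\frac{\sqrt{p_2}\,\eta}N\Big).
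\end{align*}
For the ideal ensemble, whose resistivity is $N/(N+\epsilon)$, both errors vanish. The variance rate of $g$ is at most $Cp_2/N$. Its drift lies in $[-Cg^2/N,-cg^2/N]$ and equals
\begin{equation}\label{eq:driftg}
-N^{-1}\big(\Tr Y\,\Tr Y'+\epsilon\kappa p_2+O(\sqrt{p_2}\,\eta)\big).
\end{equation}
\end{lma}

\begin{proof}
By \eqref{eq:dS}, $\dd r'=\iu t'\,\dd\mfb\,t$ with $\mfb=H_{-+}$. Write $\vartheta_{\mu\nu}$ for the corresponding block of $\vartheta$. Then $\dd\mfb_{\mu\nu}\dd\mfb_{\mu'\nu'}=0$ and
\[
\dd\mfb_{\mu\nu}\overline{\dd\mfb_{\mu'\nu'}}=N^{-1}w_\mu w_\nu(1+\vartheta_{\mu\nu})(\delta_{\mu\mu'}\delta_{\nu\nu'}+\epsilon\,\delta_{\mu\nu'}\delta_{\nu\mu'})\,\dd s .
\]
For $i,j\ge0$ let $I_{ij}\dd s=N\Tr(X^i\dd r'^*X'^j\dd r')$. Since $r'X^jr'^*=X'^j-X'^{j+1}$, It\^o's formula shows that $p_k=\Tr(1-r'^*r')^k$ has drift
\begin{equation}\label{eq:I}
\frac kN\Big(-I_{k-1,0}+\sum_{i+j=k-2}(I_{ij}-I_{i,j+1})\Big).
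\end{equation}
With $P=(tt^*)^{i+1}$ and $P'=(t'^*t')^{j+1}$,
\[
I_{ij}=\sum_{\mu,\nu}w_\mu w_\nu(1+\vartheta_{\mu\nu})\big(P_{\nu\nu}P'_{\mu\mu}+\epsilon P_{\nu\mu}P'_{\nu\mu}\big).
\]
If $\epsilon=1$ then $t'^*t'=(tt^*)^T$. In particular $cg^2\le I_{00}\le Cg^2$ in both classes. We have $|P_{\nu\mu}|^2\le\tau_\mu\tau_\nu$, and similarly for $P'$. Hence the terms containing $\vartheta$ are $O(|\tau|_2^2+|\tau'|_2^2)=O(\sqrt{p_2}\,\eta)$. The remaining terms add up to
\[
\Tr(X^iY)\Tr(X'^jY')+\epsilon\Tr(YX^iYX^j).
\]
Replace $Y,Y'$ by $\sqrt\kappa X,\sqrt\kappa X'$. This changes $\Tr Y$ and $\Tr Y'$ by at most $\zeta$. It changes every other trace by $O(\sqrt{p_2}\,\eta)$, by the Cauchy--Schwarz inequality. What is left is $\kappa(p_{i+1}p_{j+1}+\epsilon p_{i+j+2})$, and \eqref{eq:I} gives the claims on the drifts.

The martingale part of $\dd p_k$ is $-2k\operatorname{Re}\Tr(K_k\dd r')$ with $K_k=X^{k-1}r'^*$. The matrix $\hat K_k=tK_kt'$ satisfies $|(\hat K_k)_{\nu\mu}|^2\le\tau_\nu\tau'_\mu$, and it is symmetric if $\epsilon=1$. Therefore
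\begin{align*}
\frac{\dd\langle p_k,p_l\rangle}{\dd s}
&=\frac{4kl}{\beta N}\operatorname{Re}\sum_{\mu,\nu}w_\mu w_\nu(1+\vartheta_{\mu\nu})(\hat K_k)_{\nu\mu}\overline{(\hat K_l)_{\nu\mu}}\\
&=\frac{4kl}{\beta N}\Big(\operatorname{Re}\Tr(YK_kY'K_l^*)+O(\sqrt{p_2}\,\eta)\Big).
\end{align*}
The same replacement turns the trace into $\kappa(p_{k+l}-p_{k+l+1})$. For the ideal ensemble, $\vartheta_{\mu\nu}=0$, $Y=\sqrt\kappa X$ and $Y'=\sqrt\kappa X'$, so no error is made.
\end{proof}

\begin{lma}\label{lma:apriori}
\textup{(a)} For all $s\ge0$, $\ \|g(s)\|_n\le C\frac N{1+s}\ep{-cs/N}$.

\noindent\textup{(b)} For $s\le N$, $\ \|g(s)\|_n\le Cg_0$ and $\|1/g(s)\|_2\le C(1+1/g_0)$.

\noindent\textup{(c)} For the ideal ensemble and $\hat s=s/(N+\epsilon)\ge4$, $\ \bbE\log g\le-2\hat s/\beta+4\sqrt{\hat s}$.
\end{lma}

\begin{proof}
By Lemma~\ref{lma:gen} and Jensen's inequality, $m=\|g\|_n$ satisfies $N\dot m\le-cm^2+Cm$, with $m(0)=g_0\le N$. This gives the first bound in (b), and also $\|g\|_n\le C(1+N/(1+s))$. The drift of $g^{-2}$ is at most $C(1+g^{-2})/N$, which gives the second bound in (b).

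Next let $0<\alpha\le\frac12$ and consider $p_\alpha=\Tr(1-r'^*r')^\alpha$. This is a smooth concave function on $\{\|r'\|<1\}$, because $r'\mapsto1-r'^*r'$ is operator concave and $X\mapsto\Tr X^\alpha$ is concave and increasing. Its drift is thus a sum of nonpositive terms, one for each independent real component of $\mfb$, weighted by the variance of that component. So it is at most $c$ times the drift for $w\equiv1$, $\vartheta\equiv0$.

For these parameters, $N$ times the drift of $\Tr f(X)$ equals
\[
\sum_{i\ne j}T_iT_j\frac{\psi(T_i)-\psi(T_j)}{T_i-T_j}+\frac2\beta\sum_iT_i^2\psi'(T_i),\qquad\psi(T)=(1-T)f'(T).
\]
Indeed, for $f=T^k$ this is $\caL p_k$, and the general case follows by $C^2$ approximation near the spectrum. Take $f=T^\alpha$. Then $T^2\psi'\le-\alpha(1-\alpha)T^\alpha$. For $x=T_j/T_i\le1$, the term $(i,j)$ is at most
\[
-\alpha T_j^\alpha\,\frac{1-x^{1-\alpha}}{1-x}\le-\alpha(1-\alpha)T_i^\alpha T_j^\alpha .
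\]
Moreover $\sum_{i\ne j}T_i^\alpha T_j^\alpha\ge\max(0,p_\alpha^2-p_\alpha)$. Hence the drift of $p_\alpha$ is at most $-b\max(p_\alpha^2,2p_\alpha/\beta)$. Here $b=c\alpha(1-\alpha)/N$ in general, and $b=\alpha(1-\alpha)/(N+\epsilon)$ for the ideal ensemble. It follows that $\bbE p_\alpha\le1$ at $s=1/b$, and
\[
\bbE p_\alpha(s)\le\exp(2-2bs/\beta)\qquad\text{for }s\ge1/b .
\]
Now $g\le p_{1/2}$ and $(\bbE g^n)^2\le\bbE g\;\bbE g^{2n-1}$ complete the proof of (a). For (c), use $\bbE\log g\le\alpha^{-1}\log\bbE p_\alpha$ with $\alpha=\hat s^{-1/2}$.
\end{proof}

\subsection{Radiative transfer}

Let $\rho_{\mu\nu}=|r_{\mu\nu}|^2$. By unitarity, $\rho\one=\one-\tau$ and $\rho^T\one=\one-\tau'$. Define
\[
Q_\rho=\frac1N(w+\rho w)w^T-2\omega W,\qquad
R(\rho)=\frac1N(w+\rho w)(w+\rho^Tw)^T-2\omega(W\rho+\rho W).
\]
Direct multiplication gives, for every symmetric $\tilde\rho$,
\begin{gather}
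\one^TQ_\rho=-N^{-1}(w\cdot\tau')\,w^T,\qquad R(\rho)\one=-Q_\rho\tau,\label{eq:sums}\\
R(\rho)-R(\tilde\rho)=Q_\rho(\rho-\tilde\rho)+(\rho-\tilde\rho)Q_{\tilde\rho}^T .\label{eq:diff}
\end{gather}
The matrix $Q_\rho$ has nonnegative off-diagonal entries and nonpositive column sums. The flow of $\dot y=Q_{\rho(u)}y$ therefore preserves positivity and contracts $|\cdot|_1$, along every path.

\begin{lma}\label{lma:eqs}
Let $A,B$ be test vectors and $X_A=t^*At$.

\noindent\textup{(a)} $\dd X_A=X_{Q_\rho^TA}\,\dd s+\dd Z_A$, where the drift of $Z_A$ has the form $t^*Kt$ with $\|K\|\le C/N$. The variance rates of $Z_A$ and $\Tr Z_A$ are at most $Cg^2/N$ and $Cp_2/N$, respectively.

\noindent\textup{(b)} $\dd\rho=R(\rho)\,\dd s+\dd\caN$, where the drift and the variance rate of $A^T\caN B$ are $O(1)$. Both are $O(g/N)$ if $A=\one$ or $B=\one$.
\end{lma}

\begin{proof}
By \eqref{eq:dS}, $\dd t=\iu(1,r)\,\dd H\binom10t-(\omega W+O(1/N))t\,\dd s$. By \eqref{eq:self},
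\[
\dd t^*A\,\dd t=t^*\Big(N^{-1}\Tr(WA+Wr^*Ar)\,W+O(1/N)\Big)t\,\dd s,
\]
and the trace equals $A\cdot(w+\rho w)$. This identifies the drift in (a). The martingale part is $\iu t^*A(1,r)\,\dd H\binom10t$ plus its adjoint, so the bounds stated after \eqref{eq:self} give the variance rates.

Likewise, $\dd r=\iu(1,r)\,\dd H\binom r1-(\omega Wr+\omega rW+O(1/N))\,\dd s$, and
\[
\dd r\,B\,\dd r^*=\Big(N^{-1}\big(B\cdot(w+\rho^Tw)\big)(W+rWr^*)+O(1/N)\Big)\dd s .
\]
Since $A^T\rho B=\Tr(ArBr^*)$, its drift is $A^TR(\rho)B+O(1)$. Its martingale part is $\Tr(K\dd H)$ with $\|K\|\le C$, which has variance rate $O(1)$. Finally, $A^T\rho\one=\Tr A-\Tr X_A$ and \eqref{eq:sums} give $A^T\dd\caN\one=-\Tr\dd Z_A$. This settles the case $B=\one$, and the case $A=\one$ follows by mirror symmetry.
\end{proof}

The next lemma is a discrete form of classical facts about a semi-infinite atmosphere, namely Chandrasekhar's $H$-function and the Hopf--Bronstein relation \cite{Cha}. We obtain the stationary solution by matrix scaling, as in \cite{Sin}.

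\begin{lma}\label{lma:stat}
There is a symmetric, doubly stochastic matrix $\rho^\infty$ with $R(\rho^\infty)=0$. For $Q=Q_{\rho^\infty}$ there is a probability vector $\pi$ with
\[
Q\pi=0,\qquad|\pi|_\infty\le C/N,\qquad\pi\cdot w=\sqrt\kappa .
\]
If $\pi\cdot A=0$, then $|\ep{uQ^T}A|_\infty\le2\ep{-cu}|A|_\infty$ for $u\ge0$.
\end{lma}

\begin{proof}
For $\chi\in(0,\infty)^N$ put
\[
\rho^\infty_{\mu\nu}=\frac{\chi_\mu\chi_\nu}{2\omega N(w_\mu+w_\nu)}.
\]
The function $\sum_{\mu,\nu}\rho^\infty_{\mu\nu}-2\sum_\mu\log\chi_\mu$ of $\chi$ is coercive. At a minimizer, $\rho^\infty\one=\one$. Summing $\rho^\infty_{\mu\nu}$ against $w_\mu+w_\nu$, and against $w_\mu^{-1}+w_\nu^{-1}$, yields
\[
\sum_\mu\chi_\mu=2\omega N,\qquad\Big(\sum_\mu\frac{\chi_\mu}{w_\mu}\Big)^2=4\omega N\sum_\mu\frac1{w_\mu}.
\]
Hence $(w+\rho^\infty w)_\mu=\sum_\nu\rho^\infty_{\mu\nu}(w_\mu+w_\nu)=\chi_\mu$. This gives $R(\rho^\infty)=0$ and $c\le\chi_\mu\le C$. The probability vector $\pi_\mu\propto\chi_\mu/w_\mu$ then has the three stated properties.

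The matrix $Q^T$ generates the Markov chain that leaves $\mu$ at rate $2\omega w_\mu\ge c$ and draws its new state from the fixed law $\chi/(2\omega N)$. Two copies of this chain can be made to meet at rate $c$, which proves the last claim.
\end{proof}

We call $A$ \emph{centered} if $\pi\cdot A=0$. In particular $w-\sqrt\kappa\one$ is centered. Given a final length $s$ and a centered test vector $A$, we write $A_u=\ep{(s-u)Q^T}A$. This vector is centered, and $|A_u|_\infty\le2\ep{-c(s-u)}$.

\subsection{Equivalence of the channels}\label{sub:equiv}

The noise $\caN$ is controlled only against test vectors, while the flow of $Q_\rho$ is random and contracts $|\cdot|_1$. The two can be combined because the random part of $Q_\rho$ has rank one.

\begin{lma}\label{lma:stab}
Let $\dd y=Q_{\rho(u)}y\,\dd u+\dd x$ on $[0,s]$, with $y(0)\in\bbR^N$ deterministic. Suppose that for every test vector $A$, the drift of $A\cdot x$ and the square root of its variance rate have $L^n$ norm at most $F(u)$, where $F$ is nondecreasing. Then, for every test vector $A$,
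\[
\|A\cdot y(s)\|_n\le|y(0)|_1+CF(s)+C\int_0^sF(u)\,\dd u .
\]
\end{lma}

\begin{proof}
Let $\tilde y(u)=\int_0^u\ep{-2\omega W(u-u')}\dd x(u')$. By \eqref{eq:bdg}, $\|A\cdot\tilde y(u)\|_n\le CF(u)$ for every test vector $A$. The difference $y-\tilde y$ solves the ordinary differential equation
\[
\partial_u(y-\tilde y)=Q_\rho(y-\tilde y)+N^{-1}(w+\rho w)\,(w\cdot\tilde y).
\]
Hence $|y(s)-\tilde y(s)|_1\le|y(0)|_1+C\int_0^s|w\cdot\tilde y|\,\dd u$.
\end{proof}

Let $B$ be a centered test vector. By \eqref{eq:diff}, the process $y=(\rho-\rho^\infty)B_u$ satisfies the hypotheses of Lemma~\ref{lma:stab}, with $\dd x=\dd\caN B_u$, $F(u)=C\ep{-c(s-u)}$ and $|y(0)|_1\le CN\ep{-cs}$. Together with the mirror symmetry, this gives for test vectors $A,B$
\begin{equation}\label{eq:relax}
\|A^T(\rho(s)-\rho^\infty)B\|_n\le C(1+N\ep{-cs})\qquad\text{if $A$ or $B$ is centered.}
\end{equation}
The next estimate takes the place of the isotropy assumption.

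\begin{lma}\label{lma:key}
For $s\le N$,
\begin{gather*}
\|\eta(s)\|_n\le C\big(\ep{-cs}\min(g_0,\sqrt{g_0})+N^{-1/2}g_0\big),\qquad
\|\zeta(s)\|_n\le C(\ep{-cs}+N^{-1/2})\,g_0,\\
\bbE\big[\eta(s)/g(s)\big]\le C(\ep{-cs}+N^{-1/2})(1+g_0).
\end{gather*}
\end{lma}

\begin{proof}
Let $A$ be a centered test vector. We have $(Q_\rho^T-Q^T)A_u=N^{-1}\big(A_u^T(\rho-\rho^\infty)w\big)w$. So Lemma~\ref{lma:eqs}(a) gives
\[
X_A(s)=X_{A_0}(0)+\int_0^s\frac{A_u^T(\rho(u)-\rho^\infty)w}{N}\,Y(u)\,\dd u+\int_0^s\dd Z_{A_u}(u),
\]
where $A_u$ is held fixed in the last differential. By \eqref{eq:relax}, the scalar in front of $Y$ has $L^{2n}$ norm at most $C\ep{-c(s-u)}(N^{-1}+\ep{-cu})$. For any matrix $K$ we have $\|t^*Kt\|_\HS\le\|K\|\sqrt{p_2}$ and $|\Tr t^*Kt|\le\|K\|g$. By Lemma~\ref{lma:apriori}(b), $\|\sqrt{p_2(u)}\|_{2n}\le C\min(g_0,\sqrt{g_0})$ and $\|g(u)\|_{2n}\le Cg_0$. Now \eqref{eq:bdg} shows that $\|X_A(s)\|_\HS$ obeys the bound claimed for $\eta$, and $\Tr X_A(s)$ the bound claimed for $\zeta$. Taking $A$ proportional to $w-\sqrt\kappa\one$ controls $Y-\sqrt\kappa X$.

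To control $\tau$, average over $A\in\{\pm1\}^N$. The mean of $\|X_A\|_\HS^2$ is $|\tau|_2^2$, and the mean of $(\pi\cdot A)^2$ is at most $C/N$. Since $X_A=X_{A-(\pi\cdot A)\one}+(\pi\cdot A)X$, Minkowski's inequality gives the bound for $|\tau|_2$. The primed quantities follow by mirror symmetry. The last claim follows from the first, Lemma~\ref{lma:apriori}(b) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The diffusive regime}

In this subsection $\caG(0)=1$ and $0\le s\le N$. We write $O_*(x)$ for a random variable whose $L^n$ norm is at most $C_nx$ for every $n$. Put
\[
\hat g=\frac N{\kappa(1+s)},\qquad\theta_s=(1+s)^{-1/2}+\frac{1+s}N .
\]
Use Lemma~\ref{lma:apriori}(a), and apply Lemma~\ref{lma:key} conditionally on the process up to $s/2$. This gives
\begin{equation}\label{eq:errs}
g=O_*(\hat g),\qquad\zeta+\sqrt{p_2}\,\eta=O_*\big((1+s)^{-1/2}\hat g\big).
\end{equation}
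These are relative errors, whereas we need $g$ up to $o(1)$. We therefore compare $\rho$ with the solution of $\partial_s\bar\rho=R(\bar\rho)$, $\bar\rho(0)=0$.

The matrix $\bar\rho$ is symmetric with nonnegative entries. By \eqref{eq:sums}, $\bar\tau=\one-\bar\rho\one$ solves $\partial_s\bar\tau=Q_{\bar\rho}\bar\tau$ and so stays positive. Thus $\bar\rho$ exists for all $s$, and the flow of $Q_{\bar\rho}$ contracts $|\cdot|_1$. The proof of \eqref{eq:relax}, now without noise, gives
\begin{equation}\label{eq:relaxbar}
|A^T(\bar\rho(s)-\rho^\infty)B|\le CN\ep{-cs}\qquad\text{if $A$ or $B$ is centered.}
\end{equation}
Let $\bar g=\one\cdot\bar\tau$ and $\bar y=w\cdot\bar\tau$. By \eqref{eq:sums}, $\partial_s(N/\bar g)=(\bar y/\bar g)^2\in[c,C]$, so $\bar g$ and $\bar y$ are comparable to $\hat g$. By \eqref{eq:relaxbar}, $\bar y=\sqrt\kappa\bar g+O(N\ep{-cs})$. Hence $\partial_s(N/\bar g)=\kappa+O(\ep{-cs})$, and for some $s_0=O(1)$,
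\begin{equation}\label{eq:gbar}
\frac N{\bar g}=\kappa(s+s_0)+O(\ep{-cs}),\qquad\frac{\sqrt\kappa\,\bar y}N=\frac1{1+s}+O\big((1+s)^{-2}\big).
\end{equation}

\begin{lma}\label{lma:fluct}
Let $\gamma=g-\bar g$. Then $\gamma=O_*(1)$, and both $\Tr Y$ and $\Tr Y'$ equal $\bar y+\sqrt\kappa\gamma+O_*((1+s)^{-1/2})$.
\end{lma}

\begin{proof}
By \eqref{eq:diff}, $\Delta=\rho-\bar\rho$ solves
\[
\dd\Delta=(Q_\rho\Delta+\Delta Q_{\bar\rho}^T)\,\dd u+\dd\caN,\qquad\Delta(0)=0 .
\]
Let $A,B$ be test vectors. First let $\tilde B_u$ solve $\partial_u\tilde B_u=-Q_{\bar\rho(u)}^T\tilde B_u$ with $\tilde B_s=B$. It is deterministic and $|\tilde B_u|_\infty\le1$. Lemma~\ref{lma:stab} for $y=\Delta\tilde B_u$, with $F=C$, gives the rough bound
\begin{equation}\label{eq:rough}
A^T\Delta(s)B=O_*(1+s).
\end{equation}

Now let $B$ be centered and $y=\Delta B_u$. Then
\begin{equation}\label{eq:y}
\dd y=Q_\rho y\,\dd u+b_u\,\Delta w\,\dd u+\dd\caN B_u,\qquad b_u=N^{-1}B_u^T(\bar\rho(u)-\rho^\infty)w .
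\end{equation}
By \eqref{eq:relaxbar}, $|b_u|\le C\ep{-c(s-u)}\ep{-cu}$. In view of \eqref{eq:rough}, Lemma~\ref{lma:stab} applies with $F(u)=C\ep{-c(s-u)}$. Hence $A^T\Delta(s)B=O_*(1)$ for all $s$ and all centered test vectors $B$.

Next sum the components of \eqref{eq:y}, using \eqref{eq:sums}:
\[
\dd(\one\cdot y)=-N^{-1}(w\cdot\tau')\,(w^T\Delta B_u)\,\dd u+b_u\,\one^T\Delta w\,\dd u+\one^T\dd\caN B_u .
\]
We have $w\cdot\tau'\le Cg=O_*(N/(1+u))$. By the two bounds just proved and Lemma~\ref{lma:eqs}(b), the drift and the variance rate of $\one\cdot y$ are $O_*(\ep{-c(s-u)}/(1+u))$. So $\one^T\Delta(s)B=O_*((1+s)^{-1/2})$. Since
\[
\Tr Y'=w\cdot\tau'=\bar y+\sqrt\kappa\gamma-\one^T\Delta\,(w-\sqrt\kappa\one),
\]
the claim on $\Tr Y'$ follows. The claim on $\Tr Y$ follows by mirror symmetry.

It remains to bound $\gamma$. By \eqref{eq:driftg} and $\partial_s\bar g=-\bar y^2/N$, its drift is
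\[
-\frac{(\Tr Y-\bar y)\Tr Y'+\bar y\,(\Tr Y'-\bar y)+O(g)}N=-\frac{\sqrt\kappa\,(\Tr Y'+\bar y)}N\,\gamma+O_*\Big(\frac1{1+s}\Big).
\]
Its variance rate is $O_*(1/(1+s))$. As $\Tr Y'\ge0$ and $\bar y\ge cN/(1+s)$, we find for even $n$
\[
(1+s)\,\partial_s\|\gamma\|_n^n\le-c\|\gamma\|_n^n+C\|\gamma\|_n^{n-1}+C\|\gamma\|_n^{n-2}.
\]
Together with $\gamma(0)=0$, this gives $\|\gamma\|_n\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rmt}\textup{(i)}]
We first show, by induction on $k$, that
\begin{equation}\label{eq:lln}
d_k:=p_k-m_k\hat g=O_*(\theta_s\hat g).
\end{equation}
This step parallels the moment expansion of \cite{MS}. For $k=1$ it follows from Lemma~\ref{lma:fluct} and \eqref{eq:gbar}, since $\theta_s\hat g\ge c$. With $x=\sin^2\psi$ one has $\sum_km_kx^k/k=\psi^2$ and $\sum_km_kx^k=\psi\tan\psi$. The identity $\psi^2=(x^{-1}-1)(\psi\tan\psi)^2$ therefore reads
\begin{equation}\label{eq:rec}
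m_k=k\Big(\sum_{i+j=k+1}m_im_j-\sum_{i+j=k}m_im_j\Big).
\end{equation}
Let $k\ge2$. The quadratic part of $\caL p_k$ consists of $-2kp_1p_k$ and of terms with indices below $k$. The remaining part is $O(g)=O_*(\theta_s\hat g^2)$. Using Lemma~\ref{lma:gen}, \eqref{eq:errs}, \eqref{eq:rec} and the induction hypothesis, we see that $d_k$ has drift
\[
\frac{-2k\,d_k+O_*(\theta_s\hat g)}{1+s}
\]
and variance rate $O_*(1/(1+s))$. Also $|d_k(0)|\le CN$. Applying \eqref{eq:bdg} to $(1+s)^{2k}d_k$ proves \eqref{eq:lln}.

By Lemma~\ref{lma:fluct},
\[
\Tr Y\,\Tr Y'-\bar y^2=2\sqrt\kappa\,\bar y\gamma+O_*\big((1+s)^{-1/2}\hat g+1\big).
\]
Insert this, together with \eqref{eq:errs}, \eqref{eq:gbar} and \eqref{eq:lln}, into Lemma~\ref{lma:gen}. Since $m_2=\frac23$ and $m_2-m_3=\frac2{15}$, we get
\[
\dd\gamma=\Big(-2\gamma-\frac{2\epsilon}3+O_*(\theta_s)\Big)\frac{\dd s}{1+s}+\dd M,\qquad
\dd\langle M\rangle=\Big(\frac8{15\beta}+O_*(\theta_s)\Big)\frac{\dd s}{1+s},
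\]
where $M$ is a martingale. Integration gives
\[
\gamma(s)=-\frac\epsilon3+\xi+O_*(\theta_s),\qquad\xi=\int_0^s\Big(\frac{1+u}{1+s}\Big)^2\dd M(u),\qquad\langle\xi\rangle=\frac2{15\beta}+O_*(\theta_s).
\]
With \eqref{eq:gbar}, this yields the mean and the variance of $g$. By the Dambis--Dubins--Schwarz theorem, $\xi$ is the value of a Brownian motion $\mathcal B$ at the stopping time $\langle\xi\rangle$. Hence
\[
\bbE\big|\xi-\mathcal B(\tfrac2{15\beta})\big|^2=\bbE\big|\langle\xi\rangle-\tfrac2{15\beta}\big|\le C\theta_s,
\]
which is the Gaussian approximation.
\end{proof}

\subsection{Long wires}

\begin{proof}[Proof of Theorem~\ref{thm:rmt}\textup{(ii)}]
Constants may now depend on $f$ and $\delta$. Take $\caG$ and $\caM$ independent, and consider the composite wire
\[
\Theta(u,u')=\caG(u)\,G_0\,\caM(\kappa u')^{-1},\qquad\Xi(u,u')=\bbE f(\Theta(u,u')).
\]
We must estimate $\Xi(s,0)-\Xi(0,s)$. Given $\caM$, the process $u\mapsto\Theta$ solves \eqref{eq:sde}. Given $\caG$, the process $u'\mapsto\Theta^{-1}$ solves the ideal equation at speed $\kappa$. Since $T(\Theta^{-1})=T(\Theta)$, Lemma~\ref{lma:gen} computes both partial derivatives of $\Xi$, and they are continuous by bounded convergence. Their main terms are $\frac\kappa N\bbE\caL f$ and $\frac\kappa{N+\epsilon}\bbE\caL f$, evaluated on the \emph{same} random matrix. As $|\caL f|\le Cg(1+g)^C$, we obtain
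\begin{equation}\label{eq:interp}
|(\partial_u-\partial_{u'})\Xi|\le\frac CN\,\bbE\big[(1+g)^C(\zeta+\eta+g/N)\big],
\end{equation}
where $g,\eta,\zeta$ refer to $\Theta(u,u')$.

Let $u+u'=s$ and $l=\min(u,s/2,N)$, and let $g_0$ be the conductance of $\Theta(u-l,u')$. One of $u-l$ and $u'$ is at least $s/4$. Lemma~\ref{lma:apriori}(a), applied in that variable, gives $\|g_0\|_n\le C\ep{-cs/N}$. The same bound holds for $g$. Now apply Lemma~\ref{lma:key} conditionally on the interval $[u-l,u]$. Since $\ep{-cl}\le\ep{-cu}+CN^{-1/2}$, we get
\begin{equation}\label{eq:window}
\|\zeta+\eta\|_n\le C(\ep{-cu}+N^{-1/2})\,\ep{-cs/N},\qquad\bbE[\eta/g]\le C(\ep{-cu}+N^{-1/2}).
\end{equation}
Integrating \eqref{eq:interp} along $u+u'=s$ yields
\[
|\Xi(s,0)-\Xi(0,s)|\le\frac CN\,(1+sN^{-1/2})\,\ep{-cs/N}\le CN^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rmt}\textup{(iii)}]
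The bound on $\bbE g$ is Lemma~\ref{lma:apriori}(a). Set
\[
\mathcal Z=\log g(s)+\frac{2\kappa s}{\beta N},\qquad\mathcal E=\sqrt{s/N}+sN^{-3/2}.
\]
We must show that $\bbE|\mathcal Z|\le C\mathcal E$. By Lemma~\ref{lma:gen}, $\log g$ has variance rate at most $C/N$ and bounded drift
\begin{equation}\label{eq:logg}
-\frac{2\kappa}{\beta N}\,\frac{p_2-p_3}{g^2}+O\Big(\frac{g+\eta/g}N\Big).
\end{equation}
For the ideal ensemble the term $\eta/g$ is absent. Repeat the previous proof with $f=\log g$ and $G_0=1$. The right-hand side of \eqref{eq:interp} becomes $CN^{-1}\bbE[g+\eta/g+N^{-1}]$, and \eqref{eq:window} gives $|\Xi(s,0)-\Xi(0,s)|\le C(1+sN^{-3/2})$. We bound $\Xi(0,s)$ from above by Lemma~\ref{lma:apriori}(c), or by Lemma~\ref{lma:apriori}(a) if $\kappa s<4(N+\epsilon)$. The result is $\bbE\mathcal Z\le C\mathcal E$.

For the negative part of $\mathcal Z$, integrate \eqref{eq:logg} for $\caG$ from $N$ to $s$, using $p_2-p_3\le g^2$. Lemma~\ref{lma:apriori} gives $\bbE|\log g(N)|\le C$ and $\int_N^\infty\bbE g\,\dd u\le CN$. Lemma~\ref{lma:key}, applied on $[u-N/2,u]$, gives $\bbE[\eta/g]\le CN^{-1/2}$ at every $u\ge N$. The martingale part has $L^2$ norm at most $C\sqrt{s/N}$. Hence $\bbE\mathcal Z_-\le C\mathcal E$, and $\bbE|\mathcal Z|=\bbE\mathcal Z+2\bbE\mathcal Z_-\le C\mathcal E$.
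\end{proof}

\section{Proof of the weak coupling limits}\label{sec:proof2}

In this section, constants may depend on $E,h_1,h_2,\varphi$ and the law of $V$, but not on $N$, $\lambda$ or $L$.

\begin{proof}[Proof of Lemma~\ref{lma:res}]
Fix the four signs, and let the angles of a quadruple range over the whole torus $\{\phi_a-\phi_b+\phi_c-\phi_d=0\}$. We claim that $\ep{\iu\Omega}=1$ for all $E$ only if the quadruple is trivial. Denote $a,-b,c,-d$ by $(\sigma_i,\phi_i)$, $i=1,\dots,4$. Since $\alpha$ is odd and $q$ is even,
\[
\sum_i\phi_i=0,\qquad\Omega=\sum_i\big(\alpha(\phi_i)-\sigma_iq(\phi_i)\big),\qquad\partial_E\Omega=\sum_i\frac{\sigma_i}{v(\phi_i)}.
\]
Triviality means that the four labels form two pairs of opposite labels.

As a function of $E$, $1/v(\phi)$ continues analytically up to $2h_1\cos\phi+2\varrho(\phi)$, where it diverges. This point increases strictly with $\cos\phi$. So the functions $1/v(\phi)$ with distinct $\cos\phi$ are linearly independent. If $\partial_E\Omega\equiv0$, we can therefore renumber so that
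\[
\sigma_2=-\sigma_1,\quad\phi_2=\pm\phi_1,\qquad\sigma_4=-\sigma_3,\quad\phi_4=\pm\phi_3 .
\]
If $\phi_2=-\phi_1$ or $\phi_4=-\phi_3$, then both hold, and the quadruple is trivial. Otherwise $\phi_2=\phi_1$, $\phi_4=\phi_3$, $\sin\phi_1\ne0$, and $\phi_3\in\{-\phi_1,\pi-\phi_1\}$. Since $|\alpha|<\pi/2$, the condition $\ep{\iu\Omega}=1$ now reads $\alpha(\phi_1)+\alpha(\phi_3)=0$. As $\alpha(\phi)$ has the sign of $\sin\phi$, this forces $\phi_3=-\phi_1$. The labels are then $(\pm,\phi_1)$ and $(\pm,-\phi_1)$, which is again trivial. This proves the claim. The first statement of the lemma follows by analyticity in $E$.

Let $\mathcal T$ be the set of trivial points of the torus. The function $\int_{E_1}^{E_2}|\ep{\iu\Omega}-1|^2\dd E$ is real analytic in $(\phi,E_1,E_2)$, and it vanishes exactly when $\phi\in\mathcal T$ or $E_1=E_2$. By {\L}ojasiewicz's inequality \cite{BM}, the modulus of a real analytic function is bounded below, on a compact set, by a constant times a power of the distance to its zero set. A nontrivial quadruple of channels has distance at least $c/N$ from $\mathcal T$; for $\beta=2$ this uses $0<\varphi<\pi$. So for such a quadruple, and for $E_1<E_2$ in a compact interval $\mathcal J$ on which \eqref{eq:energy} holds,
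\[
\int_{E_1}^{E_2}|\ep{\iu\Omega}-1|^2\,\dd E\ge c\,\min(N^{-1},E_2-E_1)^C,
\]
with constants depending on $\mathcal J$. For $K_0$ and $N$ large, every component of $\{E\in\mathcal J:|\ep{\iu\Omega}-1|<N^{-K_0}\}$ thus has length at most $N^{-5}$. These sets belong to one semialgebraic family, parametrized by the $\ep{\iu\phi_i}$ and the threshold. Their number of components is therefore uniformly bounded \cite{vdD}. There are at most $16N^3$ quadruples, so the Borel--Cantelli lemma gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:micro}\textup{(a)}]
The convergence of transfer matrices is that of \cite[Proposition 9]{BBD}. We recall why $\cha_N>0$ suffices. In \eqref{eq:microcov}, the sum of $\ep{-\iu x\Omega}$ over any interval has modulus at most $2/\cha_N$, unless the quadruple is trivial. By the Lindeberg--Feller invariance principle, the martingale $\lambda\sum_{x\le s/\lambda^2}H_x$ converges to the Hermitian Brownian motion $\tilde H$ with
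\[
\dd\tilde H_{ab}\,\dd\tilde H_{cd}=N^{-1}\sqrt{w_aw_bw_cw_d}\;1_{\{(a,b,c,d)\text{ trivial}\}}\,\dd s .
\]
Solutions of linear equations driven by $L^2$-bounded martingales converge in law together with their drivers \cite[Theorem 5.4]{KP}. So $A^\lambda(\lfloor\lambda^{-2}s\rfloor)$ converges to the solution of the It\^o equation $\dd\tilde\caG=\iu\Sigma\,\dd\tilde H\,\tilde\caG$, $\tilde\caG(0)=1$. Since $\sum_b\sigma_bw_b=0$, we have $\dd\tilde H\,\Sigma\,\dd\tilde H=0$. The equation thus also holds in the Stratonovich sense.

The off-diagonal part $H^{\rm o}$ of $\tilde H$ has the covariance \eqref{eq:cov}, with the stated $\vartheta$. The diagonal part $H^{\rm d}$ does not, but it is independent of $H^{\rm o}$ and can be removed. Let $U=\exp(\iu\Sigma H^{\rm d})$. This is a diagonal unitary matrix, with $U_{\bar a\bar a}=\overline{U_{aa}}$ if $\beta=1$. The process $U^{-1}\tilde\caG$ has the same transmission eigenvalues as $\tilde\caG$. It solves \eqref{eq:sde} with the driver $\int U^{-1}\dd H^{\rm o}\,U$, which has the law of $H^{\rm o}$ by L\'evy's characterization. The same reduction applies to $\caG$. Hence the processes $T(\tilde\caG)$ and $T(\caG)$ have the same law.
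\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:micro}\textup{(b)}]
We may assume $\cha_N\ge N^{-K_0}$ and $\lambda\le1/N$, and we compare $A^\lambda$ with $\tilde\caG$. A Gronwall estimate over the whole wire would lose a factor exponential in $s$. Instead we cut the wire into at most $CN^{D+1}$ \emph{blocks}, each of at most $\lambda^{-2}/N$ layers, and use Lindeberg's replacement method twice.

\emph{Step 1: one block.} Let $1+U$ be the transfer matrix of $j\le\lambda^{-2}/N$ consecutive layers, and let $1+\tilde U=\tilde\caG(\lambda^2j)$. Both are martingales in $j$, and $\big\|\|H_x\|_\HS\big\|_3\le C\sqrt N$. By Burkholder's and Gronwall's inequalities, $\|U\|_\HS$ and $\|\tilde U\|_\HS$ have $L^3$ norm at most $C(N\lambda^2j)^{1/2}$. Consequently $U$ and $\tilde U$ differ from $\iu\lambda\Sigma\sum_xH_x$ and $\iu\Sigma\tilde H(\lambda^2j)$, respectively, by at most $CN\lambda^2j$ in $L^2$.

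Suppose that $j\le1/\lambda$. Then $U$ and $\tilde U$ have mean zero, and their third moments are at most $N^C\lambda^{3/2}$. By \eqref{eq:microcov}, their real covariance matrices differ by at most $N^C(\lambda^{3/2}+\lambda^2/\cha_N)$. Cut a block into at most $2/\lambda$ such pieces and replace them one at a time. Let $G$ and $\tilde G$ be the lattice and diffusion transfer matrices of the block. Taylor's formula gives, for every smooth function $\Phi$ on matrices,
\begin{equation}\label{eq:block}
|\bbE\Phi(G)-\bbE\Phi(\tilde G)|\le N^C\lambda^{1/2}\|\Phi\|_{C^3}.
\end{equation}

\emph{Step 2: the influence of one block.} For transfer matrices $G_1,G,G_2$ let
\begin{equation}\label{eq:Phi}
\Phi(G)=\frac1{2\pi}\int_0^{2\pi}F\big(T(G_2\,G\,\ep{\iu\psi\Sigma}G_1)\big)\,\dd\psi .
\end{equation}
Let $R\ge2$. We claim that $\Phi$ is H\"older continuous of order $\frac14$ on the transfer matrices with $\|G\|\le R$, with constant $(NR)^C$, uniformly in $G_1$ and $G_2$. The argument is a fractional moment bound in the spirit of \cite{AM}.

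By \eqref{eq:S}, the scattering data of a product $G_2G_1$ are
\[
t=t_2(1-r_1r_2')^{-1}t_1,\qquad r'=r_1'+t_1'r_2'(1-r_1r_2')^{-1}t_1 .
\]
If $\|G\|\le R$, then its reflection matrix satisfies $\|r\|^2\le1-R^{-2}$. So the data $\hat t,\hat r'$ of $G_2G$ are Lipschitz in $G$ with constant $R^C$. The transmission matrix in \eqref{eq:Phi} is $\ep{\iu\psi}\hat t\,Z_G(\ep{2\iu\psi})\,t_1$, where $Z_G(z)=(1-zr_1\hat r')^{-1}$ has norm at least $\frac12$. By the resolvent identity and Weyl's inequality, and since $|F|\le1$, the integrands for $G$ and $G'$ differ by at most
\[
C\Big(R^C\,\|G-G'\|\,\|Z_G(\ep{2\iu\psi})\|\,\|Z_{G'}(\ep{2\iu\psi})\|\Big)^{1/4}.
\]
For a unit vector $y$, the function $h(z)=\langle y,Z_G(z)y\rangle$ is analytic on the closed unit disc, with positive real part and $h(0)=1$. Thus $|h|^{1/2}\le\sqrt2\operatorname{Re}h^{1/2}$, and the mean of $|h|^{1/2}$ over the unit circle is at most $\sqrt2$. By polarization and summation over the entries, the mean of $\|Z_G\|^{1/2}$ is at most $CN^2$. The Cauchy--Schwarz inequality now proves the claim.

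Extend $\Phi$ from this set to all matrices, keeping its H\"older constant and the bound $|\Phi|\le1$. Mollify the extension at scale $\varepsilon$ and apply \eqref{eq:block}. Since $\|G\|$ and $\|\tilde G\|$ have bounded third moments, the original function \eqref{eq:Phi} satisfies
\begin{equation}\label{eq:final}
|\bbE\Phi(G)-\bbE\Phi(\tilde G)|\le N^C\big(R^{-3}+R^C\varepsilon^{1/4}+\varepsilon^{-3}\lambda^{1/2}\big).
\end{equation}
With $\varepsilon=\lambda^{1/8}$ and $R$ a small power of $1/\lambda$, this is at most $N^C\lambda^c$.

\emph{Step 3: the whole wire.} Replace the blocks by diffusion blocks in the order of increasing $x$. At each step, the product $G_1$ of the preceding blocks has the law of $\tilde\caG(u)$ for some $u$. This law is invariant under conjugation by $\ep{\iu\psi\Sigma}$, because $\sigma_a-\sigma_b+\sigma_c-\sigma_d=0$ for trivial quadruples. Also, $T$ is unchanged by right multiplication with $\ep{-\iu\psi\Sigma}$. So the average over $\psi$ in \eqref{eq:Phi} can be inserted without changing the expectation. By \eqref{eq:final}, applied conditionally on $G_1$ and $G_2$, each replacement costs at most $N^C\lambda^c$. The total cost is at most $N^{C+D}\lambda^c$, which is below $N^{-D}$ for $\lambda\le N^{-K}$ and $K$ large.

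Finally, the observables in Theorem~\ref{thm:rmt}(i) and (ii) are bounded and Lipschitz in $T$, with constants polynomial in $N$. The error terms there are at least of order $N^{-1/2}$. Enlarging $D$ gives the last assertion.
\end{proof}

\end{document}
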